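\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Ausoni--B\"okstedt duality characterizes regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a connective commutative ring spectrum with residue field $k$ of characteristic $p$, and suppose $R$ is proxy-regular (for instance, that $\pi_*R$ is Noetherian). We show that $THH(R;k)$ is Gorenstein if and only if $k$ is small over $R$ and finite over $k^p$, and that its coefficient ring is then Gorenstein too. This strengthens a theorem of Greenlees, removes one of its hypotheses and proves the converse. Sufficiency holds for $E_2$-rings and necessity for $E_3$-rings.

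For finite $k$ we extend the duality to $THH(R)$ itself, where it identifies the fibre of the cyclotomic Frobenius with a shifted Brown--Comenetz dual. We deduce the Segal conjecture, with its exact range, and the Lichtenbaum--Quillen property for regular local commutative ring spectra of finite fp-type, such as $tmf$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

B\"okstedt's calculation of $THH(\Z)$ modulo $p$ \cite{Bok} and Ausoni's calculation of $THH(ku)$ modulo $(p,v_1)$ \cite{Au} both produce Gorenstein rings. Greenlees \cite[Theorem 1.1]{Gr} found a general result of this kind. He considers a connective commutative ring spectrum $R$ mapping to a field $k$ of characteristic $p$, and assumes (i) that $k$ is a small $R$-module and (ii) that $R$ is Gorenstein of shift $a$. He concludes that $THH(R;k)$ has Noetherian homotopy and is Gorenstein of shift $-a-3$.

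Our aim is to determine exactly when this happens. It turns out that (ii) follows from (i), that (i) is necessary, that the duality already holds in the coefficient ring, and that little commutativity is needed. The terminology is recalled in Section \ref{sec:HH}. In particular, proxy-regularity is the basic finiteness condition of \cite{DGI}; it holds if $\pi_*R$ is Noetherian, and also if $k$ is small. The following combines Corollary \ref{cor:dichotomy} with Theorems \ref{thm:forward} and \ref{thm:converse}.

\begin{thm}\label{thm:main}
Let $R$ be a connective $E_3$-ring, for example a commutative one, and let $k=\pi_0(R)/\mathfrak m$ be a field of characteristic $p>0$. If $R\lra k$ is proxy-regular, the following are equivalent.
\begin{enumerate}
\item[(a)] $k$ is a small $R$-module and $[k:k^p]=p^d$ is finite.
\item[(b)] The ring spectrum $THH(R;k)$ is Gorenstein.
\item[(c)] The ring $THH_*(R;k)$ is Noetherian.
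\item[(d)] The ring $THH_*(R;k)$ is Gorenstein, and is free of finite rank over a central polynomial subring $k[x]$.
\end{enumerate}
When they hold, $R$ is Gorenstein of some shift $a$, and $THH(R;k)$ has shift $d-a-3$.

Moreover, (a) implies all the other assertions when $R$ is only an $E_2$-ring, and for $E_3$-rings (b) and (c) are equivalent without proxy-regularity.
\end{thm}

An $E_2$-structure is what one needs to make $THH(R;k)$ a ring at all. The term $d$ is a correction to \cite{Gr}, whose statement requires $k$ to be perfect (Example \ref{eg:imperfect}). The implication (b)$\Rightarrow$(a) fails without proxy-regularity, and it fails in characteristic $0$ (Example \ref{eg:sharp}).

Field coefficients do not account for Ausoni's example, nor for the ramified number rings of Lindenstrauss and Madsen \cite{LM}; both are left untreated in \cite[Examples 8.2 and 8.4]{Gr}. Our second result, proved as Theorem \ref{thm:frob}, covers them. Write $I$ for the Brown--Comenetz dual, $DM=\Hom_R(M,R)$, and $\varphi$ for the cyclotomic Frobenius.

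\begin{thm}\label{thm:second}
Let $R$ be a connective commutative ring spectrum with a finite residue field $k$ which is small over $R$. Then $THH(R)$ is Gorenstein of shift $-3$. For every $R$-module $M$ finitely built from $k$ there is a cofibre sequence of $THH(R)$-modules, natural in $M$,
$$\Sigma^{-3}I\,THH(R;DM)\lra THH(R;M)\stackrel{1\otimes\varphi}{\lra}M\otimes_R THH(R)^{tC_p}.$$
\end{thm}

The first term is bounded above, so $1\otimes\varphi$ is an isomorphism on homotopy in large degrees. A statement of this form is called a Segal conjecture for $THH(R)$. Known cases include the Adams summand \cite{AuR}, classical regular rings under finiteness hypotheses \cite[Corollary 5.3]{Mat}, $BP\langle n\rangle$ \cite[Theorem 4.0.1]{HW} and $ko$ \cite{AKAR}. In Appendix \ref{sec:LQ} we deduce the Lichtenbaum--Quillen property of Ausoni and Rognes for $TC(R)$ when $R$ is in addition local and of finite fp-type. Rognes \cite{Ro} has proposed related arithmetic dualities at the level of $K$-theory; we do not prove these.

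Theorem \ref{thm:main} has two main ingredients. The first is that $THH_*(R;k)$ is a Hopf algebra, a structure exploited by Angeltveit and Rognes \cite{AnR}. The second is that a power of B\"okstedt's class lifts from $THH_*(k)$ to $THH_*(R;k)$ for \emph{every} proxy-regular $R$. We also use the cofibre sequence of Dundas \cite[Lemma 7.1]{Gr} and, like Greenlees, pass to $p$th powers to remove obstructions. There are precedents for using Hopf algebras to study depth and the Gorenstein condition in \cite{FHT,DGI}, and our arguments about unions of finite Hopf algebras are modelled on Margolis \cite{Mar}. The closest algebraic relative of (c)$\Rightarrow$(a) is the theorem of Avramov and Iyengar \cite{AI} that finite generation of Hochschild homology forces smoothness.

Sections \ref{sec:HH} and \ref{sec:Hopf} contain background, and Section \ref{sec:lift} lifts B\"okstedt's class. The two theorems are proved in Sections \ref{sec:main} and \ref{sec:frob}. Section \ref{sec:egs} gives examples and records what remains open.

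\section{Hochschild homology with field coefficients}\label{sec:HH}

Throughout, $R$ is a connective $E_n$-ring with $2\le n\le\infty$, and $k=\pi_0(R)/\mathfrak m$ is a field of characteristic $p$. We put $d=\dim_k\Omega^1_k$, so that $[k:k^p]=p^d$ when either side is finite. Undecorated tensor products are over the sphere spectrum $\bS$, and $(-)^\vee$ is the $k$-linear dual. The category of $R$-modules is $E_{n-1}$-monoidal, as is extension of scalars along an $E_n$-map \cite[\S7.1.2]{Lu}.

\subsection{Finiteness and the Gorenstein condition}
An $R$-module is \emph{small} if it is finitely built from $R$ using cofibre sequences and retracts. We call it \emph{$k$-finite} if it is finitely built from $k$; equivalently, its total homotopy has a finite composition series with factors $k$. Following \cite{DGI,Gr}, $R$ is \emph{regular} if $k$ is small, and \emph{proxy-regular} if some nonzero module $K$ is both small and $k$-finite. The usual further requirement that $K$ builds $k$ is automatic, since $K$ builds $k\otimes_RK$, a nonzero sum of shifts of $k$. If $\pi_*R$ is Noetherian, we may take $K$ to be the Koszul complex on generators of the kernel of $\pi_*R\lra k$.

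A ring spectrum $S\lra k$ is \emph{Gorenstein of shift $a$} if $\Hom_S(k,S)\simeq\Sigma^ak$. A connected graded $k$-algebra $S_*$ is Gorenstein of shift $a$ if it is Noetherian and $\Ext_{S_*}(k,S_*)$ is one-dimensional, with internal degree minus cohomological degree equal to $a$. The two notions are related by the conditionally convergent spectral sequence
\begin{equation}\label{eq:ucss}
\Ext_{\pi_*S}(k,\pi_*S)\Rightarrow\pi_*\Hom_S(k,S).
\end{equation}

\begin{remark}
In \cite{Gr} the map $\pi_0R\lra k$ need not be onto, but that case reduces to ours. If $k$ is small, it is finite over the image $\kappa$ of $\pi_0R$. Hence $\kappa$ is a field with the same $d$, it is small as a retract of $k$, and $THH(R;k)\simeq k\otimes_\kappa THH(R;\kappa)$.
\end{remark}

\subsection{The Dundas sequence}
We fix the notation
$$\Lambda=k\otimes k,\qquad A=k\otimes_Rk,\qquad T=THH(R;k),\qquad B=THH(k).$$
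The Hochschild complex defining $T$ is the bar construction of the augmented $k$-algebra $k\otimes R$. Extending scalars along $k\otimes R\lra\Lambda\lra k$ in two steps gives
\begin{equation}\label{eq:bar}
A\simeq\Lambda\otimes_{k\otimes R}k,\qquad T\simeq k\otimes_{k\otimes R}k\simeq k\otimes_\Lambda A,\qquad B\simeq k\otimes_\Lambda k .
\end{equation}
Thus $A$ is a connective $E_{n-1}$-algebra over $\Lambda$ with $\pi_0A=k$, and the ring map $T\lra B$ is obtained by applying $k\otimes_\Lambda-$ to $A\lra k$. In particular
\begin{equation}\label{eq:dundas}
T\otimes_Ak\simeq B\quad\mbox{and}\quad k\otimes_AT\simeq B
\end{equation}
as left and right $T$-modules respectively. For commutative $R$ this is Dundas's cofibre sequence $A\lra T\lra B$.

The bar construction is a symmetric monoidal functor from augmented $k$-algebras to coalgebras. Hence $\pi_*T\lra\pi_*B$ is a map of connected Hopf algebras over $k$, and $\pi_*T$ is commutative (always in the graded sense) if $n\ge3$. For $n\ge3$ the construction of the dual Steenrod algebra, carried out in $R$-modules, also makes $\pi_*A$ a connected commutative Hopf algebra; its two units agree because $\pi_0A=k$. Its dual is the algebra $\pi_*\Hom_R(k,k)$.

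\subsection{B\"okstedt's calculation}
B\"okstedt \cite{Bok} proved that $THH_*(\Fp)=\Fp[\mu]$ with $|\mu|=2$. Hesselholt's extension to smooth algebras \cite{He} gives, on passing to filtered colimits,
\begin{equation}\label{eq:B}
\pi_*B=\Omega^*_k[\mu].
\end{equation}
The class $\mu$ is primitive, since it comes from $THH_*(\Fp;k)=k[\mu]$.

Let $\cA$ be the Steenrod algebra, $Q_j$ the Milnor primitives, and $\cA(r)$ the usual finite Hopf subalgebra, containing $Q_0,\ldots,Q_r$. For $j>r$ the image of $Q_j$ in $\cA\otimes_{\cA(r)}\Fp$ is nonzero. Put $\Lambda_0=\Fp\otimes\Fp$. For $i>0$ the homology suspension is the composite
$$\sigma:\pi_i\Lambda_0\lra\pi_i(\Fp\otimes_{\Lambda_0}\tau_{\ge1}\Lambda_0)\cong THH_{i+1}(\Fp).$$
It kills decomposables, and it is part of B\"okstedt's calculation that the indecomposable of degree $2p^j-1$ suspends to a generator (see \cite[\S5]{AnR}). So there are $c_j\in\Fp^\times$ with
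\begin{equation}\label{eq:sigma}
\sigma(z)=\sum_jc_j\langle Q_j,z\rangle\,\mu^{p^j}.
\end{equation}

\section{Two lemmas on Hopf algebras}\label{sec:Hopf}

We use three classical facts about connected graded Hopf algebras over a field \cite{MM,Mar}.
\begin{enumerate}
\item[(H1)] Such an algebra is free over each Hopf subalgebra.
\item[(H2)] If it is finite dimensional, it is a Poincar\'e duality algebra. In particular it is self-injective, with a one-dimensional socle lying in the top degree.
\item[(H3)] If it is commutative and finitely generated, then over the perfect closure of the field it becomes a finite tensor product of monogenic algebras (Borel). In particular it is Gorenstein, with the nonzero $\Ext$ group in cohomological degree equal to the Krull dimension.
\end{enumerate}

\begin{lemma}\label{lem:depth}
If a connected commutative Hopf algebra $S$ over $k$ is not finitely generated, then $\Ext_S(k,S)=0$.
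\end{lemma}

\begin{proof}
Every element lies in a finite dimensional subcoalgebra, so $S$ is the directed union of its finitely generated Hopf subalgebras. Let $S'$ be one of these, of Krull dimension $r$, and put $S''=k\otimes_{S'}S$. By (H1) and (H3), the module $\Ext_{S'}(k,S)=\Ext_{S'}(k,S')\otimes_{S'}S$ is a shifted copy of $S''$ in cohomological degree $r$. The change of rings spectral sequence therefore gives
$$\Ext^i_S(k,S)\cong\Ext^{i-r}_{S''}(k,S'')$$
up to an internal shift. If $r$ can be taken arbitrarily large, we are done.

Otherwise choose $S'$ with $r$ maximal. Every larger finitely generated Hopf subalgebra is free over $S'$ and has the same Krull dimension, so it has finite rank. Thus $S''$ is a directed union of finite dimensional Hopf subalgebras. It is infinite dimensional because $S$ is not finitely generated. Choose a strictly increasing chain $S_1\subset S_2\subset\cdots$ of these subalgebras, with union $S_\infty$.

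By (H1) the top degrees of the $S_j$ strictly increase. By (H1) and (H2), $\Ext_{S_j}(k,S'')=\mathrm{soc}(S_j)\,S''$, which vanishes in any given internal degree once $j$ is large. Since $k=\varinjlim_jS_\infty\otimes_{S_j}k$, the Milnor sequence gives $\Ext_{S_\infty}(k,S'')=0$. A further change of rings gives $\Ext_{S''}(k,S'')=0$.
\end{proof}

Combining the lemma with (H3) and \eqref{eq:ucss} gives a dichotomy.

\begin{cor}\label{cor:dichotomy}
Suppose $n\ge3$, and let $S$ be either $T$ or $A$. If $\pi_*S$ is finitely generated (equivalently, Noetherian), then $\pi_*S$ and $S$ are Gorenstein. Otherwise $\Hom_S(k,S)\simeq0$.\qed
\end{cor}

\begin{lemma}\label{lem:coherent}
Let $E$ be a ring spectrum such that $U=\pi_{-*}E$ is a connected Hopf algebra, and suppose $U$ is the union of finite dimensional Hopf subalgebras $U_1\subseteq U_2\subseteq\cdots$. Then the homotopy of any small $E$-module has the form $U\otimes_{U_j}L$ for some $j$ and some finite dimensional $L$. In particular, if a nonzero small $E$-module has finite dimensional homotopy, then $U$ is finite dimensional.
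\end{lemma}

\begin{proof}
The modules of this form are exactly the finitely presented ones, and any map between two of them is induced from some $U_j$. By (H1) induction is exact, so the class is closed under kernels and cokernels. It is also closed under extensions. The $E$-modules with finitely presented homotopy therefore form a thick subcategory, and it contains $E$. The last statement follows from (H1).
\end{proof}

\section{Lifting B\"okstedt's class}\label{sec:lift}

For regular $R$ the next result is easy, because $A$ is bounded. The converse theorem needs it without that hypothesis.

\begin{prop}\label{prop:lift}
If $R$ is proxy-regular, then $\mu^{p^j}$ lies in the image of $\pi_*T\lra\pi_*B$ for all large $j$.
\end{prop}

\begin{proof}
By \eqref{eq:bar} there is a cofibre sequence $k\otimes_\Lambda\tau_{\ge1}A\lra T\lra B$. By naturality, its connecting map takes $\sigma(z)$ to the image of $z$ under
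$$\pi_i\Lambda_0\lra\pi_iA\lra\pi_i(k\otimes_\Lambda\tau_{\ge1}A)\qquad(i>0).$$
In view of \eqref{eq:sigma}, it suffices to find $z\in\pi_{2p^j-1}\Lambda_0$ which maps to zero in $\pi_*A$ and has $\langle Q_j,z\rangle\ne0$.

Let $K\ne0$ be small and $k$-finite, shifted so that its homotopy lies in degrees $0,\ldots,c$ and $\pi_0K\ne0$. Choose an $R$-map $f:K\lra k$ and a class $\iota\in\pi_0K$ with $f(\iota)=1$. Some $p^s$ kills $\iota$, so $\iota$ extends to a map of spectra
$$K_0=\tau_{\le c}(\bS/p^s)\lra K.$$
A map $K_0\lra k$ is determined by its effect on $\pi_0$. Hence the composite with $f$ factors as $K_0\stackrel{u}{\lra}\Fp\lra k$, with $u\ne0$.

The spectrum $K_0$ is finitely built from $\Fp$. Lemma \ref{lem:coherent} for $E=\Hom(\Fp,\Fp)$ shows that $H^*(K_0;\Fp)=\cA\otimes_{\cA(r)}L$ for some $r$, and $u\in L$ since it lies in the bottom degree. For $j>r$ the element $Q_j$ belongs to a basis of $\cA$ as a right $\cA(r)$-module, so $Q_ju\ne0$. Choose $w\in H_{2p^j-1}(K_0;\Fp)$ with $\langle Q_ju,w\rangle\ne0$, and put $z=u_*w$. Then $\langle Q_j,z\rangle\ne0$.

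The image of $z$ in $\pi_*A$ is the image of $w$ under
$$\Fp\otimes K_0\lra k\otimes K\lra k\otimes_RK\stackrel{1\otimes f}{\lra}k\otimes_Rk.$$
Since $K$ is small, $k\otimes_RK$ is bounded, so this image is zero for large $j$.
\end{proof}

\section{Regularity and the Gorenstein condition}\label{sec:main}

For $x\in\pi_*T$ we write $T/x$ for the cofibre of right multiplication by $x$, which is a left $T$-module.

\subsection{Regularity is sufficient}

\begin{thm}\label{thm:forward}
Let $R$ be a regular connective $E_2$-ring, and let $m$ be the top degree of $\pi_*A$.
\begin{enumerate}
\item $R$ is Gorenstein of shift $a=-m$.
\item Suppose $d<\infty$. There is a central primitive element $x\in\pi_*T$, lifting a power of $\mu$, such that $\pi_*T$ is free of finite rank over $k[x]$. The quotient $\pi_*(T)/(x)$ is a Poincar\'e duality algebra of formal dimension $m+d+|x|-2$.
\item If $d<\infty$, both $\pi_*T$ and $T$ are Gorenstein of shift $m+d-3=d-a-3$.
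\end{enumerate}
\end{thm}

\begin{proof}
(1) Since $k$ is small, it is dualizable and $\pi_*A$ is finite dimensional. The dual $Dk=\Hom_R(k,R)$ is a module over the algebra $k$ in $R$-modules, so it is a sum $\bigoplus_i\Sigma^{a_i}k$. The monoidal functor $k\otimes_R-$ preserves duals, so $A^\vee\simeq\bigoplus_i\Sigma^{a_i}A$. Counting dimensions shows that there is just one summand. Comparing bottom degrees shows that its shift is $-m$.

(2) Regard $A$ as a module over the connective ring $A\otimes_\Lambda A^{op}$, which has $\pi_0=k$. Its Postnikov filtration is finite, with layers that are finite sums of $\Sigma^tk$ for $0\le t\le m$. Applying $k\otimes_\Lambda-$ gives a finite filtration of $T$ by $T$-bimodules. Its layers are finite sums of $\Sigma^tB$, and the layer with $t=m$ is a nonzero subobject.

By Proposition \ref{prop:lift}, choose $x\in\pi_*T$ lifting some $\mu^{p^j}$. The kernel $\mathfrak n$ of $\pi_*T\lra\pi_*B$ annihilates the homotopy of each layer, so $\mathfrak n$ is nilpotent. Since $\pi_*B$ is commutative, the operator $\mathrm{ad}(x):y\mapsto xy-yx$ also vanishes on the homotopy of each layer, so it too is nilpotent. In characteristic $p$ we have $\mathrm{ad}(x^{p^r})=\mathrm{ad}(x)^{p^r}$. After replacing $x$ by a $p^r$th power, we may therefore assume that $x$ is central.

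Write its coproduct as $\psi(x)=x\otimes1+1\otimes x+y$. Since $\mu^{p^j}$ is primitive, $y$ lies in the nilpotent ideal $\mathfrak n\otimes\pi_*T+\pi_*T\otimes\mathfrak n$. The first two terms are central, so
$$\psi(x^{p^r})=x^{p^r}\otimes1+1\otimes x^{p^r}+y^{p^r}.$$
After a second replacement, $x$ is both central and primitive. Say it lifts $\mu^q$.

Now $k[x]$ is a central polynomial Hopf subalgebra. By (H1), $\pi_*T$ is free over it, and $Q=\pi_*(T)/(x)=\pi_*(T/x)$ is a connected Hopf algebra. The module $T/x$ is filtered with layers that are finite sums of $\Sigma^tB/\mu^q$. By \eqref{eq:B}, the homotopy of $B/\mu^q$ is finite dimensional with top degree $d+|x|-2$. So $Q$ is finite dimensional, and it has Poincar\'e duality by (H2). The layer $t=m$ has top degree $m+d+|x|-2$, while the quotient of $T/x$ by this layer has homotopy only in lower degrees. This identifies the top degree of $Q$.

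(3) The ring $\pi_*T$ is Noetherian by (2). Since $x$ is a central nonzerodivisor, change of rings gives
$$\Ext^{i}_{\pi_*T}(k,\pi_*T)\cong\Sigma^{-|x|}\Ext^{i-1}_Q(k,Q).$$
The right side is nonzero only for $i=1$, where it is a copy of $k$ in internal degree $m+d-2$. Now apply \eqref{eq:ucss}.
\end{proof}

\begin{remark}
If $n\ge3$ and $k$ is perfect, (H3) makes the answer more explicit: $THH_*(R;k)$ is the tensor product of one polynomial algebra with finitely many exterior and truncated polynomial algebras.
\end{remark}

\subsection{Regularity is necessary}

\begin{thm}\label{thm:converse}
Let $R$ be a proxy-regular connective $E_3$-ring. If $\Hom_T(k,T)\not\simeq0$, then $R$ is regular and $d<\infty$.
\end{thm}

\begin{proof}
By Corollary \ref{cor:dichotomy}, $\pi_*T$ is finitely generated and $T$ is Gorenstein. The fibre $k\otimes_\Lambda\tau_{\ge1}A$ of $T\lra B$ has no homotopy below degree $1$. So $\pi_1T$ maps onto $\pi_1B=\Omega^1_k$, and $d<\infty$. Fix a nonzero $R$-module $K$ which is small and $k$-finite.

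\emph{Step 1: $\pi_*A$ is finitely generated.} By Proposition \ref{prop:lift}, choose $x\in\pi_*T$ lifting some $\mu^q$ with $q>0$. By \eqref{eq:dundas}, $k\otimes_AT/x\simeq B/\mu^q$ has finite dimensional homotopy. Since $A$ is connective with $\pi_0A=k$ and $T/x$ is bounded below, a minimal cell structure shows that $T/x$ is a small $A$-module.

Suppose $\pi_*A$ is not finitely generated. Then $\Hom_A(k,A)\simeq0$ by Corollary \ref{cor:dichotomy}, and so by \eqref{eq:dundas}
$$\Hom_T(B,T/x)\simeq\Hom_A(k,T/x)\simeq0.$$
The $T$-module $k$ is a $B$-module, so it is built from $B$, and therefore $\Hom_T(k,T/x)\simeq0$. This says that $x$ acts invertibly on $\pi_*\Hom_T(k,T)$. That is impossible, because this group is one-dimensional and $|x|>0$.

\emph{Step 2: $\pi_*A$ is finite dimensional.} Let $G_j$ be the quotient of $\pi_*A$ by the ideal generated by the $p^j$th powers of all homogeneous elements of positive degree. As $\pi_*A$ is commutative of characteristic $p$, this is a quotient Hopf algebra. It is finite dimensional by Step 1, and it agrees with $\pi_*A$ below degree $p^j$. Hence the homotopy of $E=\Hom_R(k,k)$ is the union of the finite dimensional Hopf subalgebras $G_j^\vee$.

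Consider the $E$-module $\Hom_R(K,k)$. It is small and nonzero because $K$ is $k$-finite and nonzero. Its homotopy is finite dimensional because $K$ is small. By Lemma \ref{lem:coherent}, $\pi_*E=(\pi_*A)^\vee$ is finite dimensional.

\emph{Step 3: $k$ is small.} By Step 2, the functor
$$M\longmapsto\Hom_R(k,k\otimes_RM)\simeq\Hom_k(A,k\otimes_RM)$$
preserves sums. Since $K$ is finitely built from $k$, so does
$$M\longmapsto\Hom_R(k,K\otimes_RM)\simeq\Hom_R(k\otimes_RDK,M).$$
Thus $k\otimes_RDK\simeq(k\otimes_RK)^\vee$ is a small $R$-module. It is a nonzero sum of shifts of $k$, so $k$ is small.
\end{proof}

This completes the proof of Theorem \ref{thm:main}. Indeed, (a)$\Rightarrow$(d) and the shifts are given by Theorem \ref{thm:forward}, (d)$\Rightarrow$(c) is clear, (c)$\Leftrightarrow$(b) is Corollary \ref{cor:dichotomy}, and (b)$\Rightarrow$(a) is Theorem \ref{thm:converse}.

\section{Duality and the cyclotomic Frobenius}\label{sec:frob}

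In this section $R$ is commutative and regular, and $k$ is finite. We keep $m$ and $x$ from Theorem \ref{thm:forward}. Put $X=THH(R)$, so that $THH(R;M)=M\otimes_RX$ for an $R$-module $M$. We regard $X^{tC_p}$ as an $X$-algebra through the Frobenius $\varphi:X\lra X^{tC_p}$ of \cite{NS}, and write $\Phi$ for the fibre of $\varphi$.

\subsection{The Frobenius inverts $x$}
Hesselholt and Madsen \cite{HM} proved that the Frobenius of $B$ identifies $B^{tC_p}$ with $B[1/\mu]$. We will transport this to $T$ by making the Dundas sequence equivariant. The idea is closely related to the Frobenius with coefficients and the cyclic invariance studied in \cite{KMN}.

Let $\cC$ be the $\infty$-category of triples $(Y,Y',Y\to (Y')^{tC_p})$, where $Y$ is a spectrum and $Y'$ is a spectrum with $C_p$-action. This is a model for genuine $C_p$-spectra. Colimits and tensor products are formed in each component. The Tate diagonal defines the norm
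$$NM=(M,\,M^{\otimes p},\,M\to(M^{\otimes p})^{tC_p}).$$
This functor is symmetric monoidal and preserves geometric realizations, so it preserves relative tensor products. A generator $g$ of $C_p$ acts as a natural automorphism of $N$, which is the identity on the first component.

For a commutative ring spectrum $S$, let $\underline S=(THH(S),THH(S),\varphi)$. As a $C_p$-space, the circle is the homotopy coequalizer of $1,g:C_p\rightrightarrows C_p$. Accordingly, the construction of $\varphi$ from the norm \cite{ABGHLM}, \cite[\S\S III.2--3, IV.2]{NS} exhibits $\underline S$, naturally in $S$, as the coequalizer of
\begin{equation}\label{eq:coeq}
1,g:NS\rightrightarrows NS
\end{equation}
in commutative algebras of $\cC$.

\begin{lemma}\label{lem:exact}
Let $Z=(Y,Y',\phi)$ be a commutative $NS$-algebra in $\cC$. For an $S$-module $M$, the structure map of $Z\otimes_{NS}NM$ is a natural map
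$$Y\otimes_SM\lra\Psi_Z(M):=(Y'\otimes_{S^{\otimes p}}M^{\otimes p})^{tC_p}$$
between exact functors from $S$-modules to $Y$-modules. If $M$ is small, it is equivalent to $\phi\otimes_SM$.
\end{lemma}

\begin{proof}
Exactness is proved as in \cite[Proposition III.1.1]{NS}. A cofibre sequence $M'\to M\to M''$ gives a finite equivariant filtration of $M^{\otimes p}$ by $S^{\otimes p}$-modules. The end layers are $(M')^{\otimes p}$ and $(M'')^{\otimes p}$, and the others are induced from the trivial group. Induced layers remain induced after tensoring with $Y'$, so their Tate constructions vanish.

The structure map extends to a natural map $(Y')^{tC_p}\otimes_SM\lra\Psi_Z(M)$. This is an equivalence for $M=S$, and hence for all small $M$.
\end{proof}

\begin{prop}\label{prop:invert}
The map $k\otimes_R\varphi:T\lra k\otimes_RX^{tC_p}$ identifies its target with $T[1/x]$.
\end{prop}

\begin{proof}
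Put $Z=\underline R\otimes_{NR}Nk$. Since $k$ is small over $R$, Lemma \ref{lem:exact} shows that $k\otimes_R\varphi$ is the structure map of $Z$.

By \eqref{eq:coeq}, $Z$ is the coequalizer of the composites of $NR\lra Nk$ with $1$ and $g$. On the other hand $NA=Nk\otimes_{NR}Nk$ is the coequalizer of the two evident maps $NR\rightrightarrows Nk\otimes Nk=N\Lambda$. Extending scalars along $(1,g):N\Lambda\lra Nk$, we obtain
$$Z\simeq Nk\otimes_{N\Lambda}NA.$$
This is natural in $R$, and for $R=k$ it reads $\underline k\simeq Nk\otimes_{N\Lambda}Nk$. So $Z$ is an $NA$-algebra, and the natural map $Z\lra\underline k$ induces $Z\otimes_{NA}Nk\simeq\underline k$.

Now apply Lemma \ref{lem:exact} with $S=A$. The $A$-modules $M$ for which $T\otimes_AM\lra\Psi_Z(M)$ is the localization inverting $x$ form a thick subcategory. For $M=k$ the map is the Frobenius of $B$, on which $x$ acts as a power of $\mu$, so the subcategory contains $k$. Since $\pi_*A$ is finite dimensional, $A$ is finitely built from $k$. The subcategory therefore contains $A$, which is the assertion.
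\end{proof}

\subsection{The fibre of the Frobenius}

\begin{thm}\label{thm:frob}
The ring spectrum $X$ is Gorenstein of shift $-3$. For $k$-finite $R$-modules $M$ there is a natural equivalence of $X$-modules
$$M\otimes_R\Phi\simeq\Sigma^{-3}I(DM\otimes_RX),$$
and this module is the $k$-cellularization of $M\otimes_RX$ over $X$.
\end{thm}

\begin{proof}
Theorem \ref{thm:forward}(1) gives, for every $X$-module $Y$, equivalences of $T$-modules
\begin{equation}\label{eq:coind}
\Hom_X(T,Y)\simeq\Hom_R(k,Y)\simeq\Sigma^{-m}k\otimes_RY.
\end{equation}
Hence $\Hom_X(k,X)\simeq\Sigma^{-m}\Hom_T(k,T)\simeq\Sigma^{-3}k$.

We next identify $\Phi_1=\Hom_R(k,\Phi)$. Write $T_*=\pi_*T$. By \eqref{eq:coind} and Proposition \ref{prop:invert},
$$\pi_*\Phi_1\cong\Sigma^{-m-1}\,T_*[1/x]/T_*.$$
By Theorem \ref{thm:forward}(2), this is isomorphic to $\Sigma^{-3}T_*^\vee$ as a graded vector space. Its socle is a shift of the socle of $T_*/(x)$, so it is the one-dimensional top group $\pi_{-3}\Phi_1$. Choose a nonzero homomorphism $\lambda:\pi_{-3}\Phi_1\lra\Q/\Z$. It is adjoint to a map of $T$-modules
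\begin{equation}\label{eq:phi1}
\Phi_1\lra\Sigma^{-3}IT.
\end{equation}
On homotopy this map is nonzero on the socle. Since $\pi_*\Phi_1$ is bounded above, every nonzero submodule contains the socle, so the map is injective. Both sides have the same finite order in each degree, so \eqref{eq:phi1} is an equivalence.

To pass from $T$ to $X$ we extend $\lambda$. Let $J$ be the fibre of $R\lra k$; it is small and connective. Write $J^s$ for its $s$-fold tensor power over $R$ and $R/J^s$ for the cofibre of $J^s\lra R$. Put
$$\Phi_s=\Hom_R(R/J^s,\Phi),\qquad\Phi_\infty=\varinjlim_s\Phi_s.$$
The map $k\otimes_RJ\lra k$ is null and $k$ is small, so $\Hom_R(k,-)$ kills $\varinjlim_s\Hom_R(J^s,\Phi)$. It therefore takes $\Phi_\infty\lra\Phi$ to an equivalence.

The cofibre of $\Phi_s\lra\Phi_{s+1}$ is $\Hom_R(k\otimes_RJ^s,\Phi)$, a finite sum of modules $\Sigma^{-i}\Phi_1$ with $i\ge0$. It has no homotopy above degree $-3$. Hence $\pi_{-3}\Phi_1\lra\pi_{-3}\Phi_\infty$ is injective, and $\lambda$ extends to $\pi_{-3}\Phi_\infty$. The extension is adjoint to the second of the $X$-module maps
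$$\Phi\longleftarrow\Phi_\infty\lra\Sigma^{-3}IX.$$
The functor $\Hom_R(k,-)$ takes this second map to \eqref{eq:phi1}, so it takes both maps to equivalences. If $M$ is $k$-finite, then it is small, and $DM$ is $k$-finite by Theorem \ref{thm:forward}(1). So $\Hom_R(DM,-)\simeq M\otimes_R-$ also takes both maps to equivalences. This proves the formula.

Finally, $\Hom_X(k,X^{tC_p})\simeq\Sigma^{-m}\Hom_T(k,T[1/x])\simeq0$, and hence $\Hom_X(k,M\otimes_RX^{tC_p})\simeq0$. The $X$-module $M\otimes_R\Phi$ is finitely built from $\Phi_1$, which is a bounded above $T$-module and so is built from $k$. This proves the statement about cellularization.
\end{proof}

\begin{cor}[Segal conjecture]\label{cor:segal}
Let $V\ne0$ be a finite $p$-power torsion spectrum with $V\otimes R$ $k$-finite, and let $e$ be the top degree of $H_*(V;\Fp)$. The fibre of $V\otimes\varphi$ is $\Sigma^{-3}I(DV\otimes X)$, where $DV$ is the Spanier--Whitehead dual. Its highest nonzero homotopy group is in degree $e-3$. In particular $V_*(\varphi)$ is an isomorphism in degrees $\ge e-1$.
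\end{cor}

\begin{proof}
Take $M=V\otimes R$. The spectrum $DV\otimes X$ has no homotopy below degree $-e$, and its homotopy in that degree maps onto $\pi_{-e}(DV\otimes k)\ne0$.
\end{proof}

\section{Examples}\label{sec:egs}

\subsection{Known examples revisited}

\begin{example}[Ausoni duality]
Take $R=ku$ and $M=ku/(p,v_1)$, so that $DM\simeq\Sigma^{-2p}M$. Theorem \ref{thm:frob} says that the $\Fp$-cellularization of $THH(ku;M)$ over $THH(ku)$ is $\Sigma^{2p-3}I\,THH(ku;M)$. This is Gorenstein duality with the shift $2p-3$ visible in Ausoni's calculation \cite{Au}. It holds at every prime and needs no ring structure on $M$.
\end{example}

\begin{example}[Number rings]
Let $R=\mathcal O$ be the ring of integers in a finite extension of $\Q_p$, and let $M=\mathcal O/p$. Then $DM\simeq\Sigma^{-1}M$, and we obtain duality of shift $-2$ for $THH(\mathcal O;\mathcal O/p)$. This holds whatever the ramification, in agreement with \cite{LM}.
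\end{example}

\subsection{Further examples}

\begin{example}
Hahn and Wilson \cite{HW} construct $E_3$ forms of $BP\langle h\rangle$. These are regular with $m=\sum_{i=0}^h(2p^i-1)$, so $THH_*(BP\langle h\rangle;\Fp)$ is Gorenstein of shift $m-3$. Theorem \ref{thm:forward} gives the same conclusion for any $E_2$ form.
\end{example}

\begin{example}\label{eg:imperfect}
Let $R$ be an ordinary Noetherian local ring with residue field $k$ of characteristic $p$. Then $THH(R;k)$ is Gorenstein if and only if $R$ is regular and $d<\infty$, and the shift is then $\dim R+d-3$. For $R=k=\Fp(t)$ the coefficient ring is $k[\mu]$ tensored with an exterior algebra on $dt$. Its shift is $-2$, whereas the statement in \cite{Gr} would give $-3$.
\end{example}

\begin{example}[The hypotheses]\label{eg:sharp}
(i) For $R=\bS$ and $k=\Fp$, the ring $T=\Fp$ is Gorenstein although $R$ is not regular. So Theorem \ref{thm:converse} needs proxy-regularity.

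(ii) For $R=\Q[t]/(t^2)$ and $k=\Q$, the ring $\pi_*T$ is free commutative on classes of degrees $1$ and $2$, so it is Gorenstein. So Theorem \ref{thm:converse} needs positive characteristic.

(iii) Let $P=(S^3\times S^3)\#(S^3\times S^3)$, and take the $E_2$-ring $R=\Sigma^\infty_+\Omega^2P$ with $k=\Fp$. Then $T=C_*(\Omega P;\Fp)$ is Gorenstein, by Poincar\'e duality for $P$ \cite{DGI}. But $P$ retracts up to homotopy onto $S^3\vee S^3$, so $\pi_*T$ maps onto a free associative algebra on two generators and is not Noetherian. So Corollary \ref{cor:dichotomy} needs $n\ge3$.
\end{example}

\subsection{Discussion}
Greenlees \cite[\S8.3]{Gr} reports finding no case in which the ring spectrum $THH(R;k)$ is Gorenstein while its coefficient ring is not. Corollary \ref{cor:dichotomy} shows that there is none with $R$ connective and commutative. The remaining case concerns $E_2$-rings: we do not know whether (b) implies (a) for a proxy-regular $E_2$-ring. Our proof uses the commutativity of both $\pi_*T$ and $\pi_*A$.

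\appendix
\section{The Lichtenbaum--Quillen property}\label{sec:LQ}

A connective $p$-complete spectrum $R$ has \emph{fp-type at most $h$} if the total homotopy of $V\otimes R$ is finite for the finite $p$-local spectra $V$ of type $\ge h+1$. Its cohomology $H^*R=H^*(R;\Fp)$ is then finitely presented over $\cA$ \cite[Proposition 3.2]{MR}.

\begin{thm}\label{thm:LQ}
Let $R$ be a regular connective $p$-complete commutative ring spectrum of fp-type at most $h$, with $\pi_0R$ local and $k$ finite. Then $W\otimes TC(R)$ is bounded above for every finite $p$-local spectrum $W$ of type $\ge h+2$.
\end{thm}

The strategy of combining the Segal conjecture with vanishing of the canonical map is due to Hahn and Wilson \cite{HW}. Obtaining that vanishing from a transferred class which the Frobenius inverts is the idea behind the B\"okstedt elements of \cite{BHLS}. Our task is to construct such a class. Write $\bT$ for the circle group.

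\begin{proof}
\emph{Step 1: a class in the homotopy of $R$ with finite coefficients.} Write $H^*R=\cA\otimes_{\cA(r)}L$ with $L$ finite dimensional, and put $j=r+1$. By Mitchell's theorem \cite{Mi} there is a finite $p$-local spectrum $F\ne0$ whose cohomology is free over $\cA(j)$. Let $\cE=F\otimes DF$ be its endomorphism ring, and put $P=\pi_*(\cE\otimes\Fp)=H^{-*}(D\cE)$. This is a finite dimensional graded algebra, and it is free, hence injective, over $\cA(j)$.

The class of $Q_j$ generates a nonzero cyclic submodule of $\cA(j)\otimes_{\cA(r)}\Fp$. Map this submodule onto $\Fp\cdot1\subseteq P$ by sending $Q_j$ to $1$, and extend the map by injectivity. The image $\epsilon$ of $1\otimes1$ has degree $2p^j-1$, is killed by the augmentation ideal of $\cA(r)$, and satisfies $Q_j\epsilon=1$.

The module $H^*(\cE\otimes R)\cong\cA\otimes_{\cA(r)}(H^*\cE\otimes L)$ is free of finite rank. So the spectrum $\cE\otimes R$ is a finite sum of shifts of $\Fp$. It follows that
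$$\pi_*(\cE\otimes R)=\Hom_{\cA}(H^*R,P),$$
and, since $\pi_0R$ is local, that $\cE\otimes R$ is a $k$-finite $R$-module. The unit of $R$ gives an $\cA(r)$-map $L\lra\Fp$. Composing with $\epsilon:\Fp\lra P$ and extending over $\cA$, we obtain $\tilde\epsilon\in\pi_*(\cE\otimes R)$. Its image in $\pi_*(\cE\otimes k)=P\otimes_{\Fp}k$ is $\epsilon\otimes1$, as one checks by applying each linear map $k\lra\Fp$.

\emph{Step 2: a transfer which the Frobenius inverts.} Put $Y=\cE\otimes X$. Let $\tilde b\in\pi_{2p^j}Y^{h\bT}$ be the image of $\tilde\epsilon$ under
$$\Sigma\,\cE\otimes R\lra\Sigma Y\lra\Sigma Y_{h\bT}\lra Y^{h\bT},$$
where the last map is the norm. Then the ring map $\can:Y^{h\bT}\lra Y^{t\bT}$ kills $\tilde b$.

The underlying class $b\in\pi_*Y$ is the circle operator applied to $\tilde\epsilon$, up to a multiple of $\eta$. For $\Fp$, the linear extension $\Fp\otimes\Sigma\Fp\lra THH(\Fp)$ of the circle operator induces $\pm\sigma$. So by \eqref{eq:sigma}, the components of $\Sigma\Fp\lra THH(\Fp)\simeq\bigoplus_l\Sigma^{2l}\Fp$ are $\pm c_iQ_i$ for $l=p^i$, and zero otherwise. Hence the image of $b$ in $\pi_*(\cE\otimes B)$ is
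$$\sum_i\pm c_i\,Q_i(\epsilon)\,\mu^{p^i}=\pm c_j\mu^{p^j}+\sum_{i>j}\pm c_i\,Q_i(\epsilon)\,\mu^{p^i}.$$
The coefficients in the last sum lie in negative degrees of $P$, so that sum is nilpotent. Thus $b$ acts invertibly on $\cE\otimes B[1/\mu]$.

The $X$-modules $Z$ for which $b$ acts invertibly on $\cE\otimes Z$ form a thick subcategory. It contains $B[1/\mu]$, and so it contains $T[1/x]$, because $T$ is finitely built from $B$. By Proposition \ref{prop:invert} it contains $M\otimes_RX^{tC_p}$ for all $k$-finite $M$. Taking $M=\cE\otimes R$ shows that the cofibre of left multiplication by $b$ on $Y^{tC_p}$ vanishes after tensoring with $\cE$. This cofibre is a right $\cE$-module, so it is zero.

\emph{Step 3: $\cE\otimes TC(R)$ is bounded above.} The fibre of $\varphi:Y\lra Y^{tC_p}$ is bounded above by Theorem \ref{thm:frob}. By Step 2, so is the cofibre of $b$ on $Y$. Multiplication by $\tilde b$ is an equivariant self-map of $Y$, so its cofibre on $Y^{h\bT}$ is also bounded above. In large degrees, every element of $\pi_*Y^{h\bT}$ is therefore a multiple of $\tilde b$, and is killed by $\can$. In large degrees $\varphi^{h\bT}$ is an isomorphism. By \cite{NS}, $\cE\otimes TC(R)$ is the fibre of
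$$\varphi^{h\bT}-\can:Y^{h\bT}\lra(Y^{tC_p})^{h\bT}\simeq Y^{t\bT},$$
so it is bounded above.

\emph{Step 4: lowering the type.} By the thick subcategory theorem \cite{HS}, there is a $t$ such that $W\otimes TC(R)$ is bounded above for all $W$ of type $>t$. Suppose $t\ge h+2$, and let $W$ have type $t$, with a $v_t$ self-map $v$. Since $W/v$ has type $t+1$, the map $v$ is an isomorphism on $W_*TC(R)$ in large degrees.

The purity theorem \cite{LMMT,CMNN} states that for $t\ge1$ the height $t$ telescopic localization of $K(R)$ is unchanged if $R$ is localized at the sum of the telescopes of heights $t-1$ and $t$. That localization of $R$ is zero, since $t-1>h$. As $TC(R)$ is a $K(R)$-module, it follows that $v^{-1}W\otimes TC(R)\simeq0$. Hence $W_*TC(R)$ vanishes in large degrees. Downward induction on $t$ completes the proof.
\end{proof}

\begin{example}
At every prime, $tmf^\wedge_p$ has fp-type $2$ and is regular. Regularity is clear from the coefficients for $p\ge5$, and is shown in \cite[Examples 8.6 and 8.7]{Gr} for $p=2,3$. So for any finite spectrum $V$ of type $3$, Corollary \ref{cor:segal} applies to $V$, and $V_*TC(tmf^\wedge_p)\lra v_3^{-1}V_*TC(tmf^\wedge_p)$ is an isomorphism in large degrees.
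\end{example}

\end{document}
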